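\documentclass{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Fact}[Theorem]{Fact}

\newcommand{\pos}[1]{\langle #1\rangle}
\newcommand{\comm}{\mathrel{\mathsf{C}}}
\newcommand{\Lat}{\mathsf{L}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Mach}{\mathcal{M}}
\newcommand{\Var}{\mathcal{V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\qin}{\mathsf{in}}
\newcommand{\qout}{\mathsf{out}}
\newcommand{\set}[1]{\{\,#1\,\}}

\title{Fixed Point Obstructions to Completions of\\ Orthomodular Lattices}
\author{Claude}
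\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Santocanale showed that every non-trivial quasivariety of
$\mu$-algebras has a member with no complete extension. We find the
same obstruction in a classical variety whose signature mentions no
fixed point: \emph{there is a $3$-generated modular ortholattice that
has no embedding into a $\sigma$-complete orthomodular lattice}. This
answers the completion problem for orthomodular lattices in the
negative.

We then consider finite presentations and prove that (i) some finitely
presented orthomodular lattice has an unsolvable word problem, (ii) the
quasi-identities valid in complete orthomodular lattices form a
$\Pi^{1}_{1}$-hard set, (iii) some non-trivial finitely presented
orthomodular lattice has no morphism at all into a non-trivial
$\sigma$-complete one.

Finally we add least fixed points to the signature. Unlike free
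$\mu$-lattices and free modal $\mu$-algebras, free orthomodular
$\mu$-lattices of sufficiently large rank have no completion, and some
of their $\Sigma_{1}$ fixed points are not constructive.
\end{abstract}

\section*{Introduction}

Let $a$ and $b$ be closed subspaces of a Hilbert space. By a theorem of
von Neumann \cite{vonneumann}, the projection onto their intersection
is obtained by projecting alternately onto one and the other:
\begin{align}
  \label{eq:vn}
  P_{a \land b}\,\xi & = \lim_{n \to \infty} (P_{a}P_{b})^{n}\,\xi\,.
\end{align}
The left side is a finitary lattice operation and the right side is an
infinite iteration. This paper studies what remains of \eqref{eq:vn} in
an arbitrary orthomodular lattice, and what this implies for
completions.

Our starting point is Santocanale's study of $\mu$-algebras
\cite{completions}. These are lattice ordered algebras in which certain
terms are required, by equations and equational implications, to denote
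least prefixed points. In a complete lattice such an element is
\emph{constructive}, that is, it is the supremum of its approximants. A
first order axiom cannot express this, and Santocanale used a reduced
power to show that every non-trivial quasivariety of $\mu$-algebras has
a member that embeds into no complete one. He contrasted this with
Boolean, modal and Heyting algebras, which always have completions. He
also showed that $\Sigma_{1}$ fixed points are constructive in
\emph{free} modal $\mu$-algebras, by exploiting the fact that the modal
operators are adjoints there. Free modal $\mu$-algebras
\cite{kozen,wal} and free $\mu$-lattices \cite{mulat} do embed into
complete ones.

For the algebras of quantum logic the corresponding question has been
open for decades: \emph{can every orthomodular lattice be embedded into
a complete orthomodular lattice?} We refer to the surveys
\cite{brunsharding,hardingwang} for its history. The usual
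constructions are known to fail. The MacNeille completion does not
preserve orthomodularity \cite{adams}, nor does the canonical
completion \cite{hardingcanonical}, and in general there is no
orthomodular completion that preserves all existing joins
\cite{harding2}. Kaplansky's theorem \cite{kaplansky} shows that a
modular ortholattice need not have a \emph{modular} orthocomplemented
completion. On the positive side, the variety generated by a finite
orthomodular lattice is closed under MacNeille completions \cite{bghr}.
None of these results decides whether some orthomodular completion
always exists.

The first part of the paper, Section \ref{sec:nocompletion}, shows that
it need not exist. Sasaki projections are adjoints, and the projection
onto $a \land b$ is bounded by a least fixed point built from the
projections onto $a$ and $b$. In a $\sigma$-complete lattice this fixed
point is constructive, which gives an order theoretic form of
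\eqref{eq:vn}. A reduced product in the style of \cite{completions}
violates it. The resulting algebra is modular and has three generators,
the least possible number. We also obtain an algebra that is
elementarily equivalent to the lattice of closed subspaces of Hilbert
space and has no morphism into any non-trivial $\sigma$-complete
orthomodular lattice.

A reduced product satisfies every quasi-identity of its factors. The
first part therefore leaves open whether the axioms of orthomodular
lattices derive all the finitary consequences that hold in complete
models. The second part shows that they do not, and that no effective
set of axioms does: the valid quasi-identities form a
$\Pi^{1}_{1}$-hard set. It follows that the obstruction already occurs
in a finitely presented orthomodular lattice, and in a free algebra
once least fixed points are added to the signature. Along the way we
construct a finitely presented orthomodular lattice with unsolvable
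word problem. Unsolvability was known for modular ortholattices
\cite{roddy} and for quasi-identities in Hilbert lattices \cite{fritz}.
Those proofs use modularity or linear algebra, and we know of no
earlier proof from the orthomodular law alone.

Two further ideas are borrowed. Transporting the relations of a group
by a second, commuting action is familiar from nonlocal games
\cite{cls}. Separating an axiomatization from its standard models by a
complexity bound is what Buszkowski did for action logic
\cite{buszkowski}. We do not settle whether free orthomodular lattices,
in the signature without fixed points, have completions or a solvable
word problem.

\tableofcontents

\section{Notation, background}

\subsection*{Orthomodular lattices}

An \emph{ortholattice} is a bounded lattice with an order reversing
involution $a \mapsto a'$ such that $a \land a' = 0$. It is
\emph{orthomodular} if $x \leq a$ implies $a \land (a' \vee x) = x$, or
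equivalently if $x \leq a$ implies $x \vee (a \land x') = a$. Modular
ortholattices are orthomodular. A \emph{morphism} preserves
$0,1,\land,\vee$ and $'$, and an \emph{embedding} is an injective
morphism. Neither is required to preserve infinite joins. A lattice is
\emph{$\sigma$-complete} if it has countable joins, and \emph{trivial}
if $0 = 1$.

We write $a \perp b$ for $a \leq b'$. We say that $a$ \emph{commutes}
with $b$, written $a \comm b$, if $a = (a \land b) \vee (a \land b')$.
The following statements are standard \cite{kalmbach}.

\begin{Fact}
  \label{fact:oml}
  Let $L$ be an orthomodular lattice and $c \in L$.
  \begin{enumerate}
  \item The relation $\comm$ is symmetric, and comparable elements
    commute. The set $C(c)$ of elements commuting with $c$ is a
    subalgebra of $L$.
  \item (Foulis--Holland.) If one of three elements commutes with the
    other two, then the three generate a distributive sublattice.
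  \item The interval $[0,c]$ is an orthomodular lattice with complement
    $z \mapsto c \land z'$, and $z \mapsto z \land c$ is a morphism
    from $C(c)$ onto $[0,c]$.
  \end{enumerate}
\end{Fact}

\subsection*{Sasaki projections}

We use modal notation for the \emph{Sasaki projection} onto $a$:
\begin{align*}
  \pos{a}x & = a \land (a' \vee x)\,.
\end{align*}
Thus $\pos{a}x \leq a$, with $\pos{a}x = x$ if $x \leq a$ and
$\pos{a}x = 0$ if $x \perp a$. The next Lemma is classical
\cite{foulis,kalmbach}. We include its proof since everything else
depends on it.

\begin{Lemma}
  \label{lemma:sasaki}
  In an orthomodular lattice:
  \begin{enumerate}
  \item \label{it:adj} $\pos{a}x \perp y$ if and only if
    $x \perp \pos{a}y$. Hence $\pos{a}$ is a left adjoint and preserves
    all existing joins.
  \item \label{it:inv} $\pos{a}z \leq z$ if and only if $a \comm z$.
  \item \label{it:comm} If $a \comm b$, then
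    $\pos{a}\pos{b} = \pos{a \land b} = \pos{b}\pos{a}$.
  \end{enumerate}
\end{Lemma}
\begin{proof}
  \ref{it:adj}: If $\pos{a}x \perp y$, then $y \leq a' \vee (a \land
  x')$, so that $\pos{a}y \leq \pos{a}(a \land x') = a \land x'$ and
  $\pos{a}y \perp x$. The converse is symmetric. The right adjoint is
  $y \mapsto (\pos{a}y')'$.

  \ref{it:inv}: If $a \comm z$, then $\pos{a}z = a \land z$ by
  distributivity. For the converse, note that $a \land (\pos{a}z)' =
  \pos{a}(a \land z') = a \land z'$. Hence $a = \pos{a}z \vee (a \land
  z')$ by orthomodularity. If $\pos{a}z \leq z$, this join is below $(a
  \land z) \vee (a \land z')$.

  \ref{it:comm}: The element $b$ commutes with $a'$ and with $b' \vee
  x$. Therefore
  \begin{align*}
    \pos{a}\pos{b}x & = a \land (a' \vee b) \land (a' \vee b' \vee x)
    = a \land b \land ((a \land b)' \vee x)\,. \qedhere
  \end{align*}
\end{proof}

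\subsection*{Hilbert lattices}

The closed subspaces of a Hilbert space $\Hil$ form a complete
orthomodular lattice $\Lat(\Hil)$, which is modular when $\Hil$ has
finite dimension. If $P_{a}$ is the orthogonal projection onto $a$,
then $\pos{a}x$ is the closure of $P_{a}(x)$, and $a \comm b$ means
that $P_{a}P_{b} = P_{b}P_{a}$. We work with real spaces; the same
proofs apply to complex ones. The standard basis of $\ell^{2}(X)$ is
written $(\delta_{x})_{x \in X}$, and every separable space of infinite
dimension is identified with $\ell^{2}$.

\begin{Lemma}
  \label{lemma:large}
  If $x \in \Lat(\ell^{2})$ has infinite dimension and infinite
  codimension, then $x \vee \pos{k}x = 1$ for some $k$.
\end{Lemma}
\begin{proof}
  Let $U$ be an isometry of $x$ onto $x'$ and put $k = \set{\xi + U\xi
    \mid \xi \in x}$. Then $P_{k}\xi = \frac{1}{2}(\xi + U\xi)$ for
  $\xi \in x$, so $\pos{k}x = k$. Clearly $x \vee k = 1$.
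\end{proof}

\subsection*{Presentations}

A \emph{presentation} $\mathcal{P}$ consists of finitely many
generators and finitely many equations between ortholattice terms in
these generators. The conditions $s \leq t$, $s \perp t$ and $s \comm
t$ count as equations. A \emph{model} of $\mathcal{P}$ in an
orthomodular lattice $L$ is an assignment of elements of $L$ to the
generators that satisfies the equations. It is trivial if $L$ is
trivial. When a model is fixed, we do not distinguish a term from its
value.

If $\Var$ is a quasivariety of orthomodular lattices, then
$\Var(\mathcal{P})$ denotes the algebra presented by $\mathcal{P}$ in
$\Var$. An equation between terms in the generators holds in
$\Var(\mathcal{P})$ exactly when it holds in every model of
$\mathcal{P}$ in a member of $\Var$.

\section{Orthomodular lattices are not completable}
\label{sec:nocompletion}

\subsection*{A hidden least fixed point}

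Let $A$ be a finite non-empty subset of an orthomodular lattice $L$ and
let $x \in L$. Consider the order preserving polynomial
\begin{align}
  \label{eq:poly}
  f_{A,x}(z) & = x \vee \bigvee_{a \in A} \pos{a}z\,.
\end{align}
Its approximants $f_{A,x}^{n}(0)$, $n \geq 0$, form an increasing
chain.

\begin{Lemma}
  \label{lemma:prefixed}
  If $f_{A,x}(z) \leq z$, then $\pos{\bigwedge A}x \leq z$.
\end{Lemma}
\begin{proof}
  By Lemma \ref{lemma:sasaki}.\ref{it:inv} we have $A \subseteq C(z)$.
  As $C(z)$ is a subalgebra, it contains $\bigwedge A$. Hence
  $\pos{\bigwedge A}x \leq \pos{\bigwedge A}z \leq z$.
\end{proof}

So every prefixed point of $f_{A,x}$ lies above the value of a fixed
ortholattice term, and this remains true in every orthomodular
extension of $L$. This is the role that the Park induction rule plays
in a $\mu$-algebra.

\begin{Definition}
  An orthomodular lattice $L$ is \emph{convergent} if, for every finite
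  non-empty $A \subseteq L$ and all $x,y \in L$,
  \begin{align*}
    f_{A,x}^{n}(0) \leq y \text{ for all } n \geq 0
    & \quad\text{implies}\quad \pos{\textstyle\bigwedge A}x \leq y\,.
  \end{align*}
\end{Definition}

\begin{Proposition}
  \label{prop:convergent}
  Every $\sigma$-complete orthomodular lattice is convergent. If $L$ is
  convergent, then so are its subalgebras and its intervals $[0,c]$.
\end{Proposition}
\begin{proof}
  In a $\sigma$-complete lattice let $z = \bigvee_{n} f_{A,x}^{n}(0)$.
  Each $\pos{a}$ preserves this join, so $f_{A,x}(z) = z$. By Lemma
  \ref{lemma:prefixed}, $\pos{\bigwedge A}x \leq z$, and $z$ is below
  any upper bound $y$ of the approximants.

  For the second statement it suffices that binary meets, binary joins
  and Sasaki projections are computed as in $L$. This is clear for a
  subalgebra. For Sasaki projections in $[0,c]$, apply the morphism $z
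  \mapsto z \land c$, which fixes $a$, $x$ and $\pos{a}x$ when $a,x
  \leq c$.
\end{proof}

\subsection*{A modular ortholattice with no complete extension}

\begin{Example}
  \label{ex:path}  For $n \geq 1$ consider $\R^{2n+1}$, with basis $\delta_{0},\ldots
  ,\delta_{2n}$, and its subspaces
  \begin{align*}
    a_{n} & = \set{\xi \mid \xi_{0} = \xi_{1},\ \xi_{2} = \xi_{3},\
      \ldots,\ \xi_{2n-2} = \xi_{2n-1}}\,,\\
    b_{n} & = \set{\xi \mid \xi_{1} = \xi_{2},\ \xi_{3} = \xi_{4},\
      \ldots,\ \xi_{2n-1} = \xi_{2n}}\,,\\
    c_{n} & = \R\delta_{0} + \R\delta_{2n}\,.
  \end{align*}
  Put $x_{n} = b_{n} \land c_{n} = \R\delta_{0}$ and $y_{n} = a_{n}
  \land c_{n} = \R\delta_{2n}$.

  The projections onto $a_{n}$ and $b_{n}$ replace pairs of adjacent
  coordinates by their mean. By induction on $j$, the $j$-th
  approximant of $f_{\{a_{n},b_{n}\},x_{n}}$ is contained in the span
  of the $\delta_{i}$ with $i < j$. It is thus orthogonal to $y_{n}$
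  whenever $j \leq 2n$. On the other hand $a_{n} \land b_{n}$ is the
  line of constant vectors. Hence $\pos{a_{n} \land b_{n}}x_{n} = a_{n}
  \land b_{n}$, which is not orthogonal to $y_{n}$.

  Form the product of the lattices $\Lat(\R^{2n+1})$ and identify two
  sequences when they agree for all but finitely many $n$. The result
  is a modular ortholattice. Let $a,b,c$ be the classes of the three
  sequences above, and let $L$ be the subalgebra that they generate.
  With $x = b \land c$ and $y = a \land c$, we have in $L$
  \begin{align}
    \label{eq:bad}
    f_{\{a,b\},x}^{j}(0) & \leq y' \quad (j \geq 0)\,, &
    \pos{a \land b}x & \not\leq y'\,.
  \end{align}
  Indeed each inequality on the left holds at almost all coordinates,
  while $\pos{a \land b}x \leq y'$ fails at every coordinate. So $L$ is
  not convergent. \qed
\end{Example}

Together with Proposition \ref{prop:convergent}, the Example proves:

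\begin{Theorem}
  \label{theo:main}
  There is a $3$-generated modular ortholattice that has no embedding
  into a $\sigma$-complete orthomodular lattice. In particular, not
  every orthomodular lattice can be embedded into a complete one.
\end{Theorem}

Three generators are necessary, since a $2$-generated orthomodular
lattice is finite \cite{kalmbach}. The argument also gives a statement
about arbitrary quasivarieties, parallel to the one in
\cite{completions}.

\begin{Theorem}
  Let $\Var$ be a quasivariety of orthomodular lattices. If every
  member of $\Var$ embeds into a $\sigma$-complete orthomodular
  lattice, then for some $n$ the inequality $\pos{a \land b}x \leq
  f^{n}_{\{a,b\},x}(0)$ holds identically in $\Var$.
\end{Theorem}
\begin{proof}
  Otherwise choose, for each $n$, elements $a_{n},b_{n},x_{n}$ of a
  member of $\Var$ that violate the $n$-th inequality, and let $y_{n}'$
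  be its right side. The reduced product of these algebras modulo the
  cofinite filter belongs to $\Var$ and satisfies \eqref{eq:bad}.
\end{proof}

The obstruction can be made to collapse the whole algebra.

\begin{Theorem}
  An ultrapower of $\Lat(\ell^{2})$ by a non-principal ultrafilter on
  $\mathbb{N}$ has no morphism into a non-trivial $\sigma$-complete
  orthomodular lattice.
\end{Theorem}
\begin{proof}
  For each $n$ identify $\ell^{2}$ with $\R^{2n+1} \otimes \ell^{2}$
  and tensor the subspaces of Example \ref{ex:path} with $\ell^{2}$. We
  have $\pos{x_{n}}\pos{a_{n} \land b_{n}}y_{n} = x_{n}$, and Lemma
  \ref{lemma:large} provides $k_{n}$ with $x_{n} \vee \pos{k_{n}}x_{n}
  = 1$. So the ultrapower has elements such that
  \begin{align*}
    f_{\{a,b\},x}^{j}(0) & \perp y \quad (j \geq 0)\,, &
    \pos{x}\pos{a \land b}y & = x\,, &
    x \vee \pos{k}x & = 1\,.
  \end{align*}
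  Morphisms preserve these relations. In a convergent lattice the first
  family gives $\pos{a \land b}x \perp y$, that is, $x \perp \pos{a
    \land b}y$. Then $x = 0$ by the second relation, and $0 = 1$ by the
  third.
\end{proof}

\section{Finitely presented and free algebras, overview}
\label{sec:overview}

The configuration \eqref{eq:bad} has infinitely many hypotheses. The
rest of the paper shows that finitely many are enough. Below,
$\Pi^{1}_{1}$ refers to the analytical hierarchy and hardness refers to
computable many-one reductions.

\begin{Theorem}
  \label{theo:hard}
  Let $\mathcal{K}$ be a class of $\sigma$-complete orthomodular
  lattices that contains $\Lat(\ell^{2})$. The set of presentations
  that have only trivial models in $\mathcal{K}$ is
  $\Pi^{1}_{1}$-hard. Hence so is the set of quasi-identities valid in
  $\mathcal{K}$.
\end{Theorem}

\begin{Theorem}
  \label{theo:fp}
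  There is a non-trivial finitely presented orthomodular lattice that
  has no morphism into a non-trivial $\sigma$-complete orthomodular
  lattice. More generally, if $\Var$ is a recursively axiomatized
  quasivariety of orthomodular lattices containing $\Lat(\ell^{2})$,
  then some non-trivial $\Var(\mathcal{P})$ has no such morphism.
\end{Theorem}

In logical terms, some finite theory is consistent in orthomodular
quantum logic and has no non-trivial complete model. Adding an
effective list of further laws of Hilbert space does not remove this
phenomenon.

For the free case we add fixed points to the signature. The
\emph{$\mu$-terms} are given by the grammar
\begin{align*}
  t & \;=\; z \mid 0 \mid 1 \mid t \land t \mid t \vee t \mid t' \mid
  \mu_{z}.t\,,
\end{align*}
where $\mu_{z}.t$ may be formed only if each free occurrence of $z$ in
$t$ is under an even number of complements. An \emph{orthomodular
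  $\mu$-lattice} is an orthomodular lattice with an interpretation of
the $\mu$-terms such that
\begin{align*}
  t(\mu_{z}.t) & \leq \mu_{z}.t\,, &
  t(y) \leq y \;& \Rightarrow\; \mu_{z}.t \leq y\,.
\end{align*}
This is a $\mu$-theory in the sense of \cite{completions}. Its models
form a recursively axiomatized quasivariety, and by Tarski's theorem
every complete orthomodular lattice is a model in exactly one way.

\begin{Theorem}
  \label{theo:free}
  There is an integer $n_{0}$ such that every free orthomodular
  $\mu$-lattice $\mathcal{F}$ on at least $n_{0}$ generators has the
  following properties.
  \begin{enumerate}
  \item \label{it:noemb} $\mathcal{F}$ has no embedding into a
    $\sigma$-complete orthomodular lattice, even as an ortholattice.
  \item \label{it:noconstr} For some polynomial \eqref{eq:poly} over
    $\mathcal{F}$, the least fixed point $\mu_{z}.f_{A,x}$ is not the
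    supremum of the approximants $f^{n}_{A,x}(0)$.
  \item \label{it:wp} The word problem of $\mathcal{F}$ is unsolvable.
  \end{enumerate}
  Moreover, the identities between $\mu$-terms that hold in all
  complete orthomodular lattices form a $\Pi^{1}_{1}$-hard set.
\end{Theorem}

The polynomial in item \ref{it:noconstr} is a constant joined with
finitely many left adjoints. In a free modal $\mu$-algebra, the
analogous fixed point is the Kleene star, the simplest one shown to be
constructive in \cite{completions}.

All three theorems come from one simulation of counter machines. A
\emph{machine} $\Mach$ has $d$ counters with values in $\Z$, a finite
set $Q$ of states with two distinct elements $\qin$ and $\qout$, and a
finite non-empty set of instructions. Put $D_{i} = \set{g \in \Z^{d}
  \mid g_{i} > 0}$. An \emph{instruction} is a tuple $I =
(p,\gamma,\tau,q)$, where $p \neq q$ are states, $\tau \in \Z^{d}$, and
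\begin{itemize}
\item either $\gamma = \Z^{d}$,
\item or $\tau = 0$ and $\gamma$ is some $D_{i}$ or its complement.
\end{itemize}
The \emph{configurations} are the elements of $Q \times \Z^{d}$, and
the \emph{$I$-transitions} are the pairs $(p,g) \to (q,g + \tau)$ with
$g \in \gamma$. We require that at most one instruction applies to each
configuration, and that none applies in the state $\qout$. Thus $\Mach$
computes a partial function $F$ on $\Z^{d}$, where $F(\hat{g}) = g$ if
$(\qout,g)$ is reachable from $(\qin,\hat{g})$. We call $\Mach$
\emph{well-founded} if there is no infinite sequence $g^{0},g^{1},
\ldots$ with $g^{0} = 0$ and $F(g^{n+1}) = g^{n}$ for all $n$.

\begin{Lemma}
  \label{lemma:wf}
  The set of well-founded machines is $\Pi^{1}_{1}$-hard. In particular
  it is not recursively enumerable.
\end{Lemma}
\begin{proof}
  Well-foundedness of primitive recursive trees $T \subseteq
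  \mathbb{N}^{\ast}$ is $\Pi^{1}_{1}$-complete \cite{rogers}. Code
  finite sequences by natural numbers, the empty one by $0$. Let $\pi$
  be the partial recursive function that sends the code of a non-empty
  node of $T$ to the code of its parent, and is undefined elsewhere.
  From an index of $T$ we can compute a register machine \cite{minsky}
  that takes $(n,0,\ldots,0)$ to $(\pi(n),0,\ldots,0)$, and that
  diverges on this input when $\pi(n)$ is undefined. Precede it by
  tests that block every input not of the form $(n,0,\ldots,0)$ with $n
  \geq 0$. To test $g_{i} \geq 0$, add $1$, test for $D_{i}$ and
  subtract $1$. Intermediate states ensure that $p \neq q$ in each
  instruction. The infinite sequences in the definition of
  well-foundedness are now exactly the infinite branches of $T$.
\end{proof}

We shall compute from each machine $\Mach$ a presentation
$\mathcal{P}_{\Mach}$ with the following two properties.

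\begin{Claim}
  \label{claim:uno}
  If $\Mach$ is well-founded, then every model of $\mathcal{P}_{\Mach}$
  in a convergent orthomodular lattice is trivial.
\end{Claim}

\begin{Claim}
  \label{claim:due}
  If $\Mach$ is not well-founded, then $\mathcal{P}_{\Mach}$ has a
  model in $\Lat(\ell^{2})$.
\end{Claim}

\begin{proof}[Proof of Theorems \ref{theo:hard} and \ref{theo:fp} from
  the Claims]
  By the Claims and Proposition \ref{prop:convergent}, $\Mach$ is
  well-founded if and only if $\mathcal{P}_{\Mach}$ has only trivial
  models in $\mathcal{K}$. The latter says that the equations of
  $\mathcal{P}_{\Mach}$ imply $0 = 1$ in $\mathcal{K}$, which is a
  quasi-identity. So Lemma \ref{lemma:wf} gives Theorem
  \ref{theo:hard}.

  The machines $\Mach$ for which $\Var(\mathcal{P}_{\Mach})$ is trivial
  form a recursively enumerable set, by the completeness theorem of
  first order logic. They are all well-founded, by Claim
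  \ref{claim:due}. Hence there is a well-founded $\Mach$ for which
  $\Var(\mathcal{P}_{\Mach})$ is non-trivial. A morphism from this
  algebra into a $\sigma$-complete orthomodular lattice yields a model
  of $\mathcal{P}_{\Mach}$, which is trivial by Claim \ref{claim:uno}.
\end{proof}

For the Hilbert lattice itself we obtain the exact complexity, which
sharpens the undecidability theorem of \cite{fritz}.

\begin{Corollary}
  The set of quasi-identities valid in $\Lat(\ell^{2})$ is
  $\Pi^{1}_{1}$-complete.
\end{Corollary}
\begin{proof}
  Hardness is Theorem \ref{theo:hard}. For the upper bound, describe an
  assignment by finitely many infinite matrices of reals. Being the
  matrix of a projection is an arithmetical condition. By $P_{a'} = 1 -
  P_{a}$ and \eqref{eq:vn}, the matrix of each term is arithmetical in
  the assignment. So validity is a universal quantification over reals
  of an arithmetical condition.
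\end{proof}

In the next section we show how finitely many equations force a group
to act on an infinite family of elements. We use the action of $\Z^{d}$
to prove the two Claims in Section \ref{sec:machines}, and we deduce
Theorem \ref{theo:free} in Section \ref{sec:free}.

\section{Group actions by Sasaki projections}
\label{sec:groups}

Let $G$ be a finitely presented group. By adding letters for inverses,
we can write $G$ as the quotient of a free monoid $S^{\ast}$, with $S$
finite, by finitely many relations that equate a word $r \in R$ with
the empty word.

\subsection*{The presentation}

The generators of $\mathcal{P}_{G}$ are an element $x$, the \emph{left
  generators} $u_{0}$, $u_{1}$, $u_{s}$ ($s \in S$), and the
\emph{right generators} $v_{0}$, $v_{1}$, $v_{s}$ ($s \in S$). Here $0$
and $1$ are not letters of $S$. For $s \in S$ define the unary
polynomials
\begin{align*}
  \lambda_{s} & =
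  \pos{u_{0}}\pos{u_{1}}\pos{u_{0}'}\pos{u_{s}}\pos{u_{0}}\,, &
  \rho_{s} & =
  \pos{v_{0}}\pos{v_{1}}\pos{v_{0}'}\pos{v_{s}}\pos{v_{0}}\,.
\end{align*}
For a word $w = s_{1}\cdots s_{n}$ put $\lambda_{w} =
\lambda_{s_{1}}\cdots \lambda_{s_{n}}$ and $\rho_{w} =
\rho_{s_{n}}\cdots \rho_{s_{1}}$. The equations of $\mathcal{P}_{G}$
are:
\begin{itemize}
\item[(G1)] each left generator commutes with each right generator,
\item[(G2)] $\lambda_{s}x = \rho_{s}x$ for $s \in S$,
\item[(G3)] $\lambda_{r}x = x$ for $r \in R$.
\end{itemize}
The relations of the group are imposed at the single element $x$. The
right generators carry them to the whole orbit of $x$.

\begin{Lemma}
  \label{lemma:action}
  In every model of $\mathcal{P}_{G}$, the element $\lambda_{w}x$
  depends only on the image $g$ of $w$ in $G$. If we denote it by
  $x_{g}$, then $\lambda_{s}x_{g} = x_{sg}$.
\end{Lemma}
\begin{proof}
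  By (G1) and Lemma \ref{lemma:sasaki}.\ref{it:comm}, every
  $\lambda_{w}$ permutes with every $\rho_{w'}$. We have $\lambda_{w}x
  = \rho_{w}x$ by induction on $w$, since
  \begin{align*}
    \lambda_{ws}x & = \lambda_{w}\rho_{s}x = \rho_{s}\lambda_{w}x
    = \rho_{s}\rho_{w}x = \rho_{ws}x\,.
  \end{align*}
  Hence, for $r \in R$ and all words $w_{1},w_{2}$,
  \begin{align*}
    \lambda_{w_{1}rw_{2}}x
    & = \lambda_{w_{1}}\lambda_{r}\rho_{w_{2}}x
    = \lambda_{w_{1}}\rho_{w_{2}}\lambda_{r}x
    = \lambda_{w_{1}}\rho_{w_{2}}x
    = \lambda_{w_{1}w_{2}}x\,.
  \end{align*}
  So inserting or deleting a word of $R$ does not change
  $\lambda_{w}x$. The last statement is immediate.
\end{proof}

\subsection*{The standard model}

Let $K$ be a separable Hilbert space of infinite dimension, and put
\begin{align*}
  \Hil_{0} & = \ell^{2}(G) \otimes K\,, &
  \Hil & = \Hil_{0} \otimes \R^{2} \otimes \R^{2}\,.
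\end{align*}
Let $L_{s}$ and $R_{s}$ be the unitary operators on $\Hil_{0}$ induced
by $\delta_{g} \mapsto \delta_{sg}$ and $\delta_{g} \mapsto
\delta_{gs}$. For a unitary $U$ on $\Hil_{0}$, the matrices
\begin{align*}
  E & = \begin{pmatrix} 1 & 0 \\ 0 & 0 \end{pmatrix}\,, &
  \Gamma(U) & = \frac{1}{2}
  \begin{pmatrix} 1 & U^{\ast} \\ U & 1 \end{pmatrix}
\end{align*}
are projections on $\Hil_{0} \otimes \R^{2}$, and a direct computation
gives
\begin{align}
  \label{eq:transport}
  E\,\Gamma(1)\,(1 - E)\,\Gamma(U)\,E & = \frac{1}{4}
  \begin{pmatrix} U & 0 \\ 0 & 0 \end{pmatrix}\,.
\end{align}
We interpret $u_{0},u_{1},u_{s}$ as the ranges of
$E,\Gamma(1),\Gamma(L_{s})$, acting on $\Hil_{0}$ and the \emph{first}
factor $\R^{2}$. We interpret $v_{0},v_{1},v_{s}$ as the ranges of
$E,\Gamma(1),\Gamma(R_{s})$, acting on $\Hil_{0}$ and the \emph{second}
factor $\R^{2}$. For a closed subspace $V$ of $\Hil_{0}$ let
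$V^{\circ}$ be the range of $P_{V} \otimes E \otimes E$. We interpret
$x$ as $(\delta_{1} \otimes K)^{\circ}$, where $1$ is the unit of $G$.

\begin{Lemma}
  \label{lemma:standard}
  This is a model of $\mathcal{P}_{G}$ in $\Lat(\Hil)$, and $x_{g} =
  (\delta_{g} \otimes K)^{\circ}$.
\end{Lemma}
\begin{proof}
  The operators $L_{s},L_{s}^{\ast}$ commute with the operators
  $R_{t},R_{t}^{\ast}$, and the two families of matrices act on
  different factors $\R^{2}$. This gives (G1). By \eqref{eq:transport},
  $\lambda_{s}$ sends a subspace to the closure of its image under
  $L_{s} \otimes E \otimes 1$. So $\lambda_{s}V^{\circ} =
  (L_{s}V)^{\circ}$, and likewise $\rho_{s}V^{\circ} =
  (R_{s}V)^{\circ}$. The remaining statements follow.
\end{proof}

\subsection*{The word problem is unsolvable}

\begin{Theorem}
  \label{theo:wp}
  There is a finitely presented orthomodular lattice with unsolvable
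  word problem. The same presentation has unsolvable word problem in
  every quasivariety of orthomodular lattices that contains
  $\Lat(\ell^{2})$.
\end{Theorem}
\begin{proof}
  By the Novikov--Boone theorem \cite{rotman} we can choose $G$ with
  unsolvable word problem. If $w$ represents the unit of $G$, then
  $\lambda_{w}x = x$ holds in all models of $\mathcal{P}_{G}$, by Lemma
  \ref{lemma:action}. Otherwise it fails in the standard model, by
  Lemma \ref{lemma:standard}.
\end{proof}

\begin{Corollary}
  Some quasi-identity holds in all finite orthomodular lattices and
  fails in $\Lat(\ell^{2})$. Hence orthomodular lattices do not have
  the finite embeddability property.
\end{Corollary}
\begin{proof}
  Let $G$ be Higman's group \cite{higman}, which is finitely presented,
  non-trivial, and has no non-trivial finite quotient. In a finite
  model of $\mathcal{P}_{G}$, Lemma \ref{lemma:action} gives an action
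  of $G$ on the finite set $\set{x_{g} \mid g \in G}$. This action is
  trivial, so $\lambda_{s}x = x$ for all $s \in S$. In the standard
  model this fails for some $s$.
\end{proof}

\section{Simulating counter machines}
\label{sec:machines}

Fix a machine $\Mach$. Let $G = \Z^{d}$, written additively, with $S =
\set{\pm e_{1},\ldots ,\pm e_{d}}$. We shall also use the auxiliary
instruction $J = (\qin,\Z^{d},0,\qout)$. It is not counted among the
instructions of $\Mach$.

\subsection*{The presentation}

The presentation $\mathcal{P}_{\Mach}$ extends $\mathcal{P}_{G}$. Its
new generators are $y_{q}$ for $q \in Q$, $h_{i}$ for $1 \leq i \leq
d$, $t_{I}$ for $I$ an instruction of $\Mach$ or $I = J$, and two more
elements $b$ and $k$. For a configuration $c = (q,g)$ put
\begin{align*}
  x_{c} & = x_{q,g} = \pos{y_{q}}x_{g}\,,
\end{align*}
where $x_{g}$ is the term $\lambda_{w}x$ for a chosen word $w$
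representing $g$. For an instruction $I = (p,\gamma,\tau,q)$, let
$h_{I}$ be $1$, $h_{i}$ or $h_{i}'$ according as $\gamma$ is $\Z^{d}$,
$D_{i}$ or the complement of $D_{i}$. Define
\begin{align*}
  a_{I} & = (t_{I} \land h_{I})'\,, &
  A & = \set{a_{I} \mid I \text{ an instruction of } \Mach}\,,\\
  m & = \bigwedge A\,, &
  \Phi & = \pos{y_{\qout}}\pos{m}\pos{y_{\qin}}\pos{t_{J}}\,.
\end{align*}
The new equations are the following, where $I$ ranges over $J$ and the
instructions of $\Mach$.
\begin{itemize}
\item[(M1)] The $y_{q}$ are pairwise orthogonal. Each $y_{q}$ and each
  $t_{I}$ commutes with each left generator.
\item[(M2)] For all $q \in Q$, $1 \leq i \leq d$ and $s \in S$:
  \begin{align*}
    x_{q,e_{i}} & \leq h_{i}\,, &
    \lambda_{s}h_{i} & \leq h_{i} \quad\text{if } s \neq -e_{i}\,,\\
    x_{q,0} & \leq h_{i}'\,, &
    \lambda_{s}h_{i}' & \leq h_{i}' \quad\text{if } s \neq e_{i}\,.
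  \end{align*}
\item[(M3)] For $I = (p,\gamma,\tau,q)$:
  \begin{align*}
    t_{I} & \leq y_{p} \vee y_{q}\,, &
    t_{I} & \comm h_{I}\,, &
    \pos{t_{I}}(x_{p,0} \vee x_{q,\tau}) & \leq x_{p,0} \vee
    x_{q,\tau}\,.
  \end{align*}
\item[(M4)] $x_{\qout,0} \leq b \leq \Phi b$ and $x_{\qout,0} \vee
  \pos{k}x_{\qout,0} = 1$.
\end{itemize}
Informally, $\pos{a_{I}}$ performs one step of the machine, forwards or
backwards. The single projection $\pos{m}$ performs a whole
computation, so that $\Phi$ represents $F$. The element $b$ represents
an infinite branch.

\begin{Lemma}
  \label{lemma:step}
  The following hold in every model of $\mathcal{P}_{\Mach}$.
  \begin{enumerate}
  \item \label{it:half} $x_{q,g} \leq h_{i}$ if $g \in D_{i}$, and
    $x_{q,g} \leq h_{i}'$ otherwise.
  \item \label{it:edge} If $c_{1} \to c_{2}$ is an $I$-transition, then
    $x_{c_{1}} \vee x_{c_{2}}$ is a prefixed point of $\pos{t_{I}}$ and
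    of $\pos{a_{I}}$.
  \item \label{it:noedge} If $c$ is not an end of an $I$-transition,
    then $\pos{a_{I}}x_{c} = x_{c}$.
  \end{enumerate}
\end{Lemma}
\begin{proof}
  By (M1) and Lemma \ref{lemma:sasaki}.\ref{it:comm}, each
  $\lambda_{s}$ permutes with $\pos{y_{q}}$ and with $\pos{t_{I}}$. In
  particular, Lemma \ref{lemma:action} gives $\lambda_{s}x_{q,g} =
  x_{q,s+g}$.

  \ref{it:half}: An element of $D_{i}$ is obtained from $e_{i}$ by
  adding letters other than $-e_{i}$. An element outside $D_{i}$ is
  obtained from $0$ by adding letters other than $e_{i}$. Now use (M2).

  \ref{it:edge}: Let $I = (p,\gamma,\tau,q)$, $c_{1} = (p,g)$, $c_{2} =
  (q,g+\tau)$ and $z = x_{c_{1}} \vee x_{c_{2}}$. Apply $\lambda_{w}$,
  with $w$ representing $g$, to the last inequality of (M3). Since
  $\lambda_{w}$ preserves joins, we get $\pos{t_{I}}z \leq z$, so $z$
  commutes with $t_{I}$. Moreover $z \leq h_{I}$. This is trivial if
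  $\gamma = \Z^{d}$; otherwise $\tau = 0$ and $g \in \gamma$, and item
  \ref{it:half} applies. Hence $z$ commutes with $h_{I}$, and thus with
  $a_{I}$.

  \ref{it:noedge}: Let $c = (r,g)$. If $r \notin \{p,q\}$, then $x_{c}
  \leq y_{r} \perp t_{I}$. If $r \in \{p,q\}$, then necessarily $\tau =
  0$ and $g \notin \gamma$, so $x_{c} \perp h_{I}$ by item
  \ref{it:half}. In both cases $x_{c} \leq a_{I}$.
\end{proof}

For $g \in \Z^{d}$, let $B_{g}$ be the set of configurations from which
$\Mach$ reaches $(\qout,g)$ in zero or more steps. The machine is
deterministic and $(\qout,g)$ has no successor. Hence, for every
transition $c_{1} \to c_{2}$ of $\Mach$,
\begin{align}
  \label{eq:basin}
  c_{1} \in B_{g} & \quad\text{if and only if}\quad c_{2} \in B_{g}\,.
\end{align}

\subsection*{Convergent models}

\begin{Proposition}[i.e. Claim \ref{claim:uno}]
  If $\mathcal{P}_{\Mach}$ has a non-trivial model in a convergent
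  orthomodular lattice, then $\Mach$ is not well-founded.
\end{Proposition}
\begin{proof}
  Fix such a model. We first show that, for every $g$,
  \begin{equation}
    \label{eq:induction}
    \text{if } x_{\qout,\hat{g}} \perp b \text{ for all } \hat{g}
    \text{ with } F(\hat{g}) = g\,,
    \text{ then } x_{\qout,g} \perp b\,.
  \end{equation}
  Assume the hypothesis of \eqref{eq:induction} and put $y =
  \pos{y_{\qin}}\pos{t_{J}}b$.

  We claim that $x_{c} \perp y$ for all $c \in B_{g}$. If the state of
  $c$ is not $\qin$, this holds because $y \leq y_{\qin}$. Otherwise $c
  = (\qin,\hat{g})$ with $F(\hat{g}) = g$. By Lemma
  \ref{lemma:step}.\ref{it:edge} for $J$,
  \begin{align*}
    \pos{t_{J}}\pos{y_{\qin}}x_{c} & = \pos{t_{J}}x_{c}
    \leq x_{\qin,\hat{g}} \vee x_{\qout,\hat{g}}\,.
  \end{align*}
  The first joinand is orthogonal to $b$ because $b \leq \Phi b \leq
  y_{\qout}$, and the second is orthogonal to $b$ by hypothesis. Two
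  applications of Lemma \ref{lemma:sasaki}.\ref{it:adj} give $x_{c}
  \perp y$.

  By Lemma \ref{lemma:step} and \eqref{eq:basin}, each $\pos{a}$ with
  $a \in A$ sends a finite join of elements $x_{c}$, $c \in B_{g}$,
  below another such join. Since $(\qout,g) \in B_{g}$, every
  approximant of $f_{A,x_{\qout,g}}$ lies below such a join, and is
  therefore orthogonal to $y$. The lattice is convergent, so
  $\pos{m}x_{\qout,g} \perp y$. As $x_{\qout,g} =
  \pos{y_{\qout}}x_{\qout,g}$, Lemma \ref{lemma:sasaki}.\ref{it:adj}
  yields
  \begin{align*}
    x_{\qout,g} & \perp \pos{y_{\qout}}\pos{m}y = \Phi b\,.
  \end{align*}
  Since $b \leq \Phi b$, this proves \eqref{eq:induction}.

  The model is non-trivial, so $x_{\qout,0} \neq 0$ by the last
  equation of (M4). As $x_{\qout,0} \leq b$, the element $x_{\qout,0}$
  is not orthogonal to $b$. Put $g^{0} = 0$. Given $g^{n}$ such that
  $x_{\qout,g^{n}}$ is not orthogonal to $b$, \eqref{eq:induction}
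  provides $g^{n+1}$ with the same property and with $F(g^{n+1}) =
  g^{n}$. Hence $\Mach$ is not well-founded.
\end{proof}

\subsection*{A model in Hilbert space}

\begin{Proposition}[i.e. Claim \ref{claim:due}]
  If $\Mach$ is not well-founded, then $\mathcal{P}_{\Mach}$ has a
  model in $\Lat(\ell^{2})$.
\end{Proposition}
\begin{proof}
  We extend the standard model of $\mathcal{P}_{G}$, taking $K = \R^{Q}
  \otimes \ell^{2}$. If $X = Q \times \Z^{d}$ is the set of
  configurations, then
  \begin{align*}
    \Hil & = \ell^{2}(X) \otimes \ell^{2} \otimes \R^{2} \otimes
    \R^{2}\,.
  \end{align*}
  For a closed subspace $V$ of $\ell^{2}(X)$, let $V^{\sharp}$ be the
  range of $P_{V} \otimes 1 \otimes 1 \otimes 1$ and let $V^{\flat}$ be
  the range of $P_{V} \otimes 1 \otimes E \otimes E$. The map $V
  \mapsto V^{\sharp}$ is a morphism, the map $V \mapsto V^{\flat}$
  preserves joins, and
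  \begin{align}
    \label{eq:sharpflat}
    \pos{V^{\sharp}}W^{\flat} & = (\pos{V}W)^{\flat}\,.
  \end{align}
  Let $N$ be the number of instructions of $\Mach$ and put $\theta =
  1/(N+1)$. For $I = (p,\gamma,\tau,q)$, let $T_{I}$ be the closed span
  of the vectors
  \begin{align}
    \label{eq:edges}
    & \delta_{(p,g)} - \theta\,\delta_{(q,g+\tau)}\,, \qquad g \in
    \Z^{d}\,.
  \end{align}
  Since $p \neq q$, these vectors have pairwise disjoint supports. We
  interpret
  \begin{align*}
    y_{q} & = \ell^{2}(\{q\} \times \Z^{d})^{\sharp}\,, &
    h_{i} & = \ell^{2}(Q \times D_{i})^{\sharp}\,, &
    t_{I} & = T_{I}^{\sharp}\,.
  \end{align*}
  By Lemma \ref{lemma:standard}, $x_{c} = (\R\delta_{c})^{\flat}$ for
  every configuration $c$.

  The subspaces $\ell^{2}(\{q\} \times \Z^{d})$ and $T_{I}$ are
  invariant under all translations. So their projections commute with
  $L_{s}$ and $L_{s}^{\ast}$, and (M1) holds. Next, $\lambda_{s}$ sends
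  $V^{\sharp}$ into $(L_{s}V)^{\sharp}$. Translation by $s$ maps
  $D_{i}$ into itself if $s \neq -e_{i}$, and maps the complement of
  $D_{i}$ into itself if $s \neq e_{i}$. This gives (M2). The first
  condition of (M3) is clear. The second is trivial if $\gamma =
  \Z^{d}$; otherwise $\tau = 0$, and each vector \eqref{eq:edges} is
  supported in $Q \times \gamma$ or in its complement. The third holds
  because $\delta_{(p,0)}$ and $\delta_{(q,\tau)}$ both project onto
  multiples of $\delta_{(p,0)} - \theta\,\delta_{(q,\tau)}$.

  We now compute $\Phi$. The element $t_{I} \land h_{I}$ corresponds to
  the span of the vectors \eqref{eq:edges} with $g \in \gamma$. Hence
  $m = Y^{\sharp}$, where
  \begin{align*}
    Y & = \set{\xi \in \ell^{2}(X) \mid \xi(c_{1}) =
      \theta\,\xi(c_{2}) \text{ for each transition } c_{1} \to c_{2}
      \text{ of } \Mach}\,.
  \end{align*}
  For $g \in \Z^{d}$ define $\omega_{g}(c) = \theta^{n}$ if $c$ reaches
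  $(\qout,g)$ in exactly $n$ steps, and $\omega_{g}(c) = 0$ if $c
  \notin B_{g}$. A configuration has at most $N$ immediate
  predecessors, so
  \begin{align*}
    \|\omega_{g}\|^{2} & \leq \sum_{n \geq 0} (N\theta^{2})^{n} <
    \infty\,.
  \end{align*}
  By \eqref{eq:basin}, $\omega_{g} \in Y$. Every $\xi \in Y$ agrees on
  $B_{g}$ with $\xi(\qout,g)\,\omega_{g}$. Thus an element of $Y$ that
  is orthogonal to $\omega_{g}$ vanishes on $B_{g}$. It follows that,
  for $c \in B_{g}$, the vector $P_{Y}\delta_{c}$ is a non-zero
  multiple of $\omega_{g}$.

  Suppose that $F(\hat{g}) = g$. The only configuration of $B_{g}$ with
  state $\qout$ is $(\qout,g)$. Using \eqref{eq:sharpflat} we obtain
  successively
  \begin{align*}
    \pos{y_{\qin}}\pos{t_{J}}x_{\qout,\hat{g}} & = x_{\qin,\hat{g}}\,,
    & \pos{m}x_{\qin,\hat{g}} & = (\R\omega_{g})^{\flat}\,,
    & \pos{y_{\qout}}(\R\omega_{g})^{\flat} & = x_{\qout,g}\,.
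  \end{align*}
  That is, $\Phi x_{\qout,\hat{g}} = x_{\qout,g}$.

  Finally, choose a sequence with $g^{0} = 0$ and $F(g^{n+1}) = g^{n}$,
  and interpret $b$ as $\bigvee_{n} x_{\qout,g^{n}}$. Then $x_{\qout,0}
  \leq b$, and $\Phi b \geq \Phi x_{\qout,g^{n+1}} = x_{\qout,g^{n}}$
  for all $n$, so $b \leq \Phi b$. The subspace $x_{\qout,0}$ has
  infinite dimension and codimension, so Lemma \ref{lemma:large}
  provides $k$. This establishes (M4).
\end{proof}

\section{Free orthomodular $\mu$-lattices are not completable}
\label{sec:free}

A least fixed point turns a presentation into a single term. Let
$\mathcal{P}$ have generators $g_{1},\ldots ,g_{n}$. By the
orthomodular law, $s = t$ is equivalent to $(s \vee t) \land (s \land
t)' = 0$. Taking a join, we can replace the equations of $\mathcal{P}$
by a single equation $\Delta = 0$. Define the $\mu$-term
\begin{align*}
  \kappa_{\mathcal{P}} & = \Big(\mu_{z}.\big(\Delta \vee
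  \bigvee_{i = 1}^{n} \pos{g_{i}}z\big)\Big)'\,.
\end{align*}

\begin{Lemma}
  \label{lemma:relativize}
  Assign arbitrary elements of an orthomodular $\mu$-lattice to
  $g_{1},\ldots ,g_{n}$, and let $\kappa$ be the value of
  $\kappa_{\mathcal{P}}$.
  \begin{enumerate}
  \item The elements $g_{i} \land \kappa$ form a model of $\mathcal{P}$
    in $[0,\kappa]$. In this model each ortholattice term $t$ has the
    value $t(g_{1},\ldots ,g_{n}) \land \kappa$.
  \item If the $g_{i}$ already form a model of $\mathcal{P}$, then
    $\kappa = 1$.
  \end{enumerate}
\end{Lemma}
\begin{proof}
  The element $\kappa'$ is a prefixed point, so $\Delta \leq \kappa'$
  and $\pos{g_{i}}\kappa' \leq \kappa'$. Hence all the $g_{i}$ belong
  to $C(\kappa)$, by Lemma \ref{lemma:sasaki}.\ref{it:inv}. The
  morphism $z \mapsto z \land \kappa$ of Fact \ref{fact:oml} sends
  $\Delta$ to $0$, which proves the first statement. If $\Delta = 0$,
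  then $0$ is a prefixed point, so $\kappa' = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:free}]
  Write $\kappa_{\Mach}$ for the term associated with
  $\mathcal{P}_{\Mach}$. Suppose that $\Mach$ is well-founded. In a
  convergent orthomodular $\mu$-lattice the interval
  $[0,\kappa_{\Mach}]$ is convergent, by Proposition
  \ref{prop:convergent}, and it carries a model of
  $\mathcal{P}_{\Mach}$, by Lemma \ref{lemma:relativize}. So by Claim
  \ref{claim:uno} the identity $\kappa_{\Mach} = 0$ holds in every
  convergent orthomodular $\mu$-lattice. If $\Mach$ is not
  well-founded, then $\kappa_{\Mach}$ takes the value $1$ in
  $\Lat(\ell^{2})$, by Claim \ref{claim:due} and Lemma
  \ref{lemma:relativize}. Thus $\kappa_{\Mach} = 0$ holds in all
  complete orthomodular lattices exactly when $\Mach$ is well-founded.
  With Lemma \ref{lemma:wf}, this proves the last statement of the
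  Theorem.

  The machines for which $\kappa_{\Mach} = 0$ holds in all orthomodular
  $\mu$-lattices form a recursively enumerable set, and they are all
  well-founded. So we can fix a well-founded $\Mach$ for which this
  identity fails in some orthomodular $\mu$-lattice. Fix also a
  finitely presented group $G$ with unsolvable word problem. Let
  $n_{0}$ bound the numbers of generators of $\mathcal{P}_{\Mach}$ and
  of $\mathcal{P}_{G}$, and let $\mathcal{F}$ be free on at least
  $n_{0}$ generators.

  The identity $\kappa_{\Mach} = 0$ fails in $\mathcal{F}$, so
  $\mathcal{F}$ is not convergent. Item \ref{it:noemb} follows from
  Proposition \ref{prop:convergent}. Moreover there are $A$, $x$ and an
  upper bound $y$ of the approximants $f_{A,x}^{n}(0)$ such that
  $\pos{\bigwedge A}x \not\leq y$. By Lemma \ref{lemma:prefixed},
  $\pos{\bigwedge A}x \leq \mu_{z}.f_{A,x}$. Hence $\mu_{z}.f_{A,x}
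  \not\leq y$, which is item \ref{it:noconstr}.

  For item \ref{it:wp}, identify the generators of $\mathcal{P}_{G}$
  with distinct free generators of $\mathcal{F}$. For a word $w$
  consider the equation
  \begin{align*}
    \lambda_{w}x \land \kappa_{\mathcal{P}_{G}} & = x \land
    \kappa_{\mathcal{P}_{G}}\,.
  \end{align*}
  If $w$ represents the unit of $G$, it holds in $\mathcal{F}$ by
  Lemmas \ref{lemma:relativize} and \ref{lemma:action}. Otherwise it
  fails in the standard model, where $\kappa_{\mathcal{P}_{G}} = 1$,
  and therefore it fails in $\mathcal{F}$. So the word problem of $G$
  reduces to that of $\mathcal{F}$.
\end{proof}

\end{document}
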